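\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\df}{\overset{\mathrm{def}}{=}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\RPC}{\operatorname{RPC}}
\newcommand{\Parisi}{\operatorname{Parisi}}
\newcommand{\e}{\mathrm{e}}

\begin{document}
\title[Ruelle cascades for the perceptron]{A quenched law of large numbers and Ruelle cascades for the perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gibbs measures of the Ising and of the spherical perceptron with Gaussian patterns converge, in the sense of overlaps, to the Ruelle cascade selected by the Parisi variational problem. The Hamiltonian is not perturbed, and no parameter is averaged over. The result covers the hinge, squared hinge and logistic losses at every density and temperature. It also covers the uniform measure on the solutions of hard constraints with any margin. We deduce it from a law of large numbers for an empirical measure, by an argument which is valid on an arbitrary configuration space.
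\end{abstract}

\maketitle

\section{Introduction}

Parisi's theory of mean field spin glasses predicts a variational formula for the free energy. It also predicts that the Gibbs measure is a Ruelle cascade \cite{Ruelle} whose parameter is the optimizer in this formula. For the SK-model the formula is due to Guerra \cite{Guerra} and Talagrand \cite{TalParisi}. By Panchenko's theorem \cite{PanUltra}, the cascade follows from the Ghirlanda--Guerra identities \cite{GG}. These hold for generic mixtures of $p$-spin interactions, and in other models they can be enforced by a perturbation. The perturbation preserves the free energy, but it need not preserve the Gibbs measure. Only recently did Aronow and Lopatto \cite{AL} determine the overlap array of non-generic even mixtures, including the SK-model.

Bolthausen and Kistler \cite{BK} turned to the perceptron to examine how universal this picture is. They viewed its Hamiltonian as a functional of an empirical measure, computed the free energy of a hierarchical version, and announced a description of that version by cascades. The perceptron itself \cite{GD} has long been expected to break replica symmetry \cite{KM,GR}, and its spherical version with negative margin is a basic model of jamming \cite{FP}. Its free energy has now been computed \cite{OAI1,OAI2}, see also \cite{CM}. As far as we know, its unperturbed overlap array has been identified only in replica symmetric situations, such as small density or convex constraints \cite{TalBook,ST}.

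We prove here that the Gibbs measure of the perceptron converges to a Ruelle cascade, with no assumption on the amount of symmetry breaking. The proof also shows that the minimizer in the Parisi formula is unique, and it uses no convexity of the functional.

The reason is that the model contains its own perturbation. Typical configurations all have the same positive overlap with the sum of the patterns. A small fraction of the patterns is strongly aligned with this direction, and these patterns are satisfied with a large margin. Each of them affects the Gibbs measure only weakly, and the first order term of this effect gives all the Ghirlanda--Guerra identities. The argument needs a preferred direction, so it does not apply to even activations.

\section{The perceptron and its Gibbs measure}

Let $\rho_N$ be a probability measure on the unit sphere of $\R^N$. The main examples are the uniform measure on $\{\pm N^{-1/2}\}^N$ and the uniform measure on the whole sphere. We refer to them as the \emph{cube} and the \emph{sphere}. The patterns $g_1,\dots,g_M$ are independent standard Gaussian vectors in $\R^N$, where $M=M_N$ is any sequence with $M/N\to a\in(0,\infty)$. We put $X_{\sigma,i}\df g_i\cdot\sigma$.

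The activation is a nondecreasing function $U:\R\to[0,1]$, $U\not\equiv1$. We write $\phi\df\log U$ and $u\df1-U$, and we always assume one of the following.
\begin{itemize}
\item[(T1)] $u(x)=0$ for all large $x$.
\item[(T2)] For some $c>0$, $\e^{cx}u(x)$ has a positive finite limit as $x\to\infty$.
\end{itemize}
Condition (T1) includes the hard constraint $U=1_{[\kappa,\infty)}$, the error count $\phi=-\beta1_{(-\infty,\kappa)}$, and the losses $\phi(x)=-\beta(\kappa-x)_+^p$, $p>0$. Condition (T2) includes the logistic loss. The Gibbs measure is
\[
\cG_N(d\sigma)\df\frac1{Z_N}\exp\Big[\sum\nolimits_{i=1}^M\phi(X_{\sigma,i})\Big]\rho_N(d\sigma),
\]
where $Z_N$ is the normalization, and $\cG_N\df\rho_N$ if $Z_N=0$. We write $\langle\cdot\rangle$ for the average over independent samples $\sigma^1,\sigma^2,\dots$ from $\cG_N$. The overlap array $R_{kl}\df\sigma^k\cdot\sigma^l$ is considered under $\E\langle\cdot\rangle$.

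We recall the limit objects. An \emph{array} is a random nonnegative definite matrix $(R_{kl})_{k,l\ge1}$ with constant diagonal, whose law is invariant under finite permutations of the indices. It satisfies the Ghirlanda--Guerra identities if
\begin{equation}\label{GG}
n\,\E\big[\Phi F(R_{1,n+1})\big]=\E\Phi\;\E F(R_{12})+\sum\nolimits_{l=2}^n\E\big[\Phi F(R_{1l})\big]
\end{equation}
for all $n$, all continuous $F$, and all continuous functions $\Phi$ of $(R_{kl})_{k,l\le n}$. Let $\cQ$ be the set of nondecreasing paths $q:[0,1)\to[0,1]$, identified when they agree almost everywhere. It is compact in $L^1$. A \emph{step path} takes the value $q_l$ on $[m_l,m_{l+1})$, where
\begin{equation}\label{partition}
0=m_0<m_1<\dots<m_k<m_{k+1}=1.
\end{equation}
The following facts are proved in \cite[Chapter 2]{PanBook}. An array satisfying (\ref{GG}) has nonnegative entries and is ultrametric, and the law of its off-diagonal part is determined by the law of $R_{12}$. For every $q\in\cQ$ there is such an array, with unit diagonal, for which $R_{12}$ has quantile function $q$. Its law $\RPC(q)$ depends continuously on $q$. For a step path, the off-diagonal entries are $q_{\alpha^i\wedge\alpha^j}$. Here the $\alpha^i\in\mathbb N^k$ are sampled from the weights $(v_\alpha)$ of the Ruelle cascade with parameters $m_1,\dots,m_k$, and $\alpha\wedge\alpha'$ is the length of the common initial segment.

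Next we describe the free energy. For a step path $q$ and $f:\R\to\R$, let $\xi_0,\dots,\xi_{k+1}$ be independent centered Gaussians with variances $q_l-q_{l-1}$, where $q_{-1}=0$ and $q_{k+1}=1$. Put $f_{k+1}\df f$ and
\begin{equation}\label{recursion}
f_{l-1}(x)\df\frac1{m_l}\log\E\exp\big[m_lf_l(x+\xi_l)\big],\qquad V_f(q)\df\E f_0(\xi_0).
\end{equation}
For bounded $f$, the functional $V_f$ extends continuously to $\cQ$. A \emph{field} is a nondecreasing step path $h$ with values in $[0,\infty)$. Let $\ell(h)+h_k/2$ be the result of the same recursion, started from $f_k=\log\cosh$, with variances $h_l-h_{l-1}$ and $h_{-1}=0$. Put
\begin{align*}
S(q)&\df\sup_h\Big[\ell(h)+\frac12\int_0^1hq\Big]&&\text{on the cube,}\\
S(q)&\df\frac12\int_0^1\Big[\frac1{1-\int_0^1\max(t,q(m))\,dm}-\frac1{1-t}\Big]dt&&\text{on the sphere.}
\end{align*}
In both cases $S$ is nonnegative and lower semicontinuous, $S(0)=0$, and $S(1)=\infty$. For bounded $\phi$ the functional
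\[
\Parisi(q,\phi)\df aV_\phi(q)+S(q)
\]
therefore attains its minimum on $\cQ$. We use the following known result.

\begin{theorem}[\cite{OAI1} for the cube, \cite{OAI2} for the sphere]\label{Th_known}
If $\phi$ is bounded and continuous, then $\lim_NN^{-1}\E\log Z_N=\inf_{q\in\cQ}\Parisi(q,\phi)$.
\end{theorem}

For general $U$ we set
\[
\phi_j\df\max(\phi,-j),\qquad\cP_j\df\min_q\Parisi(q,\phi_j),\qquad\cP\df\lim_{j\to\infty}\cP_j\in[-\infty,0].
\]
We can now state the main theorem.

\begin{theorem}\label{Th_main}
Consider the cube or the sphere, and assume one of the following.
\begin{itemize}
\item[(a)] $U$ is continuous, and $\phi$ is integrable for the standard Gaussian law.
\item[(b)] $\cP>-\infty$ on the sphere, respectively $\cP>-\log2$ on the cube.
\item[(c)] $\phi$ is bounded, and $\Parisi(\cdot,\phi)$ has a minimizer with $\sup q<1$.
\end{itemize}
Then there is $q^\star\in\cQ$ such that the law of the overlap array converges to $\RPC(q^\star)$ as $N\to\infty$. If $\phi$ is bounded, $q^\star$ is the unique minimizer of $\Parisi(\cdot,\phi)$. If not, $q^\star$ is the limit of the unique minimizers of $\Parisi(\cdot,\phi_j)$.
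\end{theorem}

In particular, the law of $R_{12}$ converges, and for every $\delta>0$
\[
\lim_{N\to\infty}\E\,\cG_N^{\otimes3}\big(R_{12}\le\min(R_{13},R_{23})-\delta\big)=0.
\]
For the passage from overlaps to nested clusters of configurations, see \cite{Jag}.

Condition (a) places no restriction on the density, the temperature or the margin. On the sphere, (b) holds for the error count at all parameters. It holds for hard constraints, of positive or negative margin, unless the volume of the solutions is superexponentially small. On the cube, (b) covers hard constraints at every density below the capacity. Indeed, $\cP<-\log2$ forces $Z_N=0$ with high probability, and $\cP=-\log2$ holds for at most one $a$, since $\cP/a$ is negative and nonincreasing. Among our examples, we do not treat the error count on the cube when the overlaps reach $1$.

The proof goes through an empirical measure, as in \cite{BK}, but we record a second coordinate. Put $M_0\df\lfloor aN/2\rfloor$ and
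\[
e_N\df\frac{g_1+\dots+g_{M_0}}{|g_1+\dots+g_{M_0}|},\qquad
L_{N,\sigma}\df\frac1{M-M_0}\sum_{i=M_0+1}^M\delta_{(X_{\sigma,i},\,g_i\cdot e_N)}.
\]

\begin{definition}
Let $\mu\in[-1,1]$, and let $\nu$ be a probability measure on $\R^2$. The model satisfies a \textbf{quenched law of large numbers} (QLLN) with limit $(\mu,\nu)$ if $\PP(Z_N=0)\to0$, if
\[
L_{N,\sigma}\to\nu\quad\text{and}\quad e_N\cdot\sigma\to\mu
\]
in probability under $\E\langle\cdot\rangle$, and if the second convergence remains true when the last pattern is deleted.
\end{definition}

This is a property of a single sample. It nevertheless determines the whole overlap array, on any configuration space.

\begin{theorem}\label{Th_universal}
Let $\rho_N$ be arbitrary, and assume a QLLN with $\mu\ne0$. Assume also that $U$ is continuous, or that no limit point of the law of $R_{12}$ has an atom at $1$. Then the law of the overlap array converges to $\RPC(q^\star)$, where $q^\star$ is determined by $(\mu,\nu)$ through formula (\ref{Laplace}) below.
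\end{theorem}

\begin{theorem}\label{Th_LLN}
Under the assumptions of Theorem \ref{Th_main}, a QLLN holds with $\mu>0$.
\end{theorem}

Below, $z$ is a standard Gaussian variable, and $\nu(\psi)$ means $\int\psi\,d\nu$. Constants $C$ do not depend on $N$ and may change from line to line. In almost sure statements, the systems of different sizes are taken to be independent.

\section{Proofs}

\subsection{Patterns with a large margin: Proof of Theorem \ref{Th_universal}}

We begin with the first order effect of a weak constraint.

\begin{lemma}\label{Le_expand}
Let $G$ be a probability measure and $0\le w\le1$ a measurable function. Let $\tilde G$ be the probability measure proportional to $(1-w)G$, or any probability measure if $G(w)=1$. Write $w_l=w(\sigma^l)$. Then for every bounded $\Psi(\sigma^1,\dots,\sigma^n)$,
\[
\Big|\tilde G^{\otimes n}(\Psi)-G^{\otimes(n+1)}\Big(\Psi\Big[1-\sum_{l=1}^nw_l+nw_{n+1}\Big]\Big)\Big|\le C_n\|\Psi\|_\infty G(w)^2.
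\]
\end{lemma}

\begin{proof}
The left side is at most $(2n+2)\|\Psi\|_\infty$, which settles the case $G(w)>1/2$. Otherwise use
\[
\Big|\prod_{l\le n}(1-w_l)-1+\sum_{l\le n}w_l\Big|\le\sum_{k<l\le n}w_kw_l
\]
and $(1-G(w))^{-n}=1+nG(w)+O(G(w)^2)$.
\end{proof}

Fix $\lambda\in\R$. For large $t$, put $(s_t,K_t)\df(\lambda/t,3t)$ under (T1), and $(s_t,K_t)\df(\lambda/c,t^{2/3})$ under (T2). Define
\[
\bar u(t)\df\E u(z+t),\qquad\chi_t(x)\df\e^{-s_t^2/2}\min\big(\e^{s_tx},\e^{|s_t|K_t}\big).
\]
Then $\bar u(t)>0$ and $\bar u(t)\to0$. Let $\Q$ be the law of an array $R$ with unit diagonal. Given $R$, let $(z_l)$ be centered Gaussian with covariance $R$. For $\Phi$ as in (\ref{GG}), put
\begin{align*}
A_t(\Q,\Phi)&\df\E\Big[\Phi\,\chi_t(z_1)\Big(1-\sum_{l=1}^nu(z_l+t)+nu(z_{n+1}+t)\Big)\Big],\\
B_t(\Q)&\df\|\chi_t\|_\infty\,\E\big[u(z_1+t)u(z_2+t)\big].
\end{align*}

\begin{lemma}\label{Le_tail}
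As $t\to\infty$,
\[
A_t(\Q,\Phi)=\E\Phi-\bar u(t)\,\E\Big[\Phi\Big(\sum_{l=1}^n\e^{-\lambda R_{1l}}-n\e^{-\lambda R_{1,n+1}}\Big)\Big]+o(\bar u(t)),
\]
and $B_t(\Q)=O(\bar u(t))$. If $U$ is continuous or $\Q(R_{12}=1)=0$, then $B_t(\Q)=o(\bar u(t))$.
\end{lemma}

\begin{proof}
Replacing $\chi_t(x)$ by $\e^{s_tx-s_t^2/2}$ changes $A_t$ by at most $C\PP(|z+s_t|>K_t)$. Moreover,
\[
\E\big[\e^{s_tz_1-s_t^2/2}u(z_l+t)\,\big|\,R\big]=\bar u(t+s_tR_{1l}).
\]
The first claim therefore follows if, uniformly in $|r|\le1$,
\begin{equation}\label{ratio}
\bar u(t+s_tr)/\bar u(t)\to\e^{-\lambda r},\qquad\PP(|z+s_t|>K_t)=o(\bar u(t)).
\end{equation}

Under (T2), $u(x)\le C\e^{-cx}$ on $\R$. By dominated convergence, $\e^{ct}\bar u(t)$ has a positive finite limit, which gives (\ref{ratio}). Also $B_t\le C\exp(Ct^{2/3}-2ct)=o(\bar u(t))$.

Under (T1), let $\kappa\df\sup\{x:u(x)>0\}$, and let $\pi_t$ be the probability measure proportional to $u(x)\e^{tx-x^2/2}dx$. Then $\pi_t\to\delta_\kappa$, the integrals $\int\e^{|x|}\pi_t(dx)$ stay bounded, and $\bar u(t)=\e^{-t^2/2+O(t)}$. Now (\ref{ratio}) follows from
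\[
\bar u(t+d)/\bar u(t)=\e^{-td-d^2/2}\int\e^{xd}\,\pi_t(dx).
\]
In this case $\|\chi_t\|_\infty\le\e^{3|\lambda|}$. Given $R_{12}=r$, the mean of $u(z_1+t)u(z_2+t)$ is at most $\E u(z+t)^2=\bar u(t)\pi_t(u)\le\bar u(t)$. If $U$ is continuous, then $\pi_t(u)\to u(\kappa)=0$. If $r<1$, the same mean is at most
\[
\PP(z_1+z_2\le2\kappa-2t\mid R_{12}=r)\le\e^{-(t-\kappa)^2/(1+r)}=o(\bar u(t)).
\]
Dominated convergence in $r$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_universal}]
Let $\cG_N'$ and $Z_N'$ belong to the system without the last pattern. Pass to any subsequence along which the laws of the overlap arrays of $\cG_N$ and $\cG_N'$ converge, say to $\Q$ and $\Q'$. Put
\[
\psi_t(x,y)\df\chi_t(x-t)\exp\Big[\frac{ty}\mu-\frac{t^2}{2\mu^2}\Big],\qquad\theta_t\df\nu(\psi_t).
\]
By symmetry between the patterns with $i>M_0$,
\begin{equation}\label{Mecke}
\E\big\langle\Phi\,L_{N,\sigma^1}(\psi_t)\big\rangle=\E\big\langle\Phi\,\psi_t(g_M\cdot\sigma^1,g_M\cdot e_N)\big\rangle.
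\end{equation}
We let $N\to\infty$ with $t$ fixed. The function $\psi_t$ is unbounded only in $y$, and the $g_i\cdot e_N$, $i>M_0$, are standard Gaussians which do not depend on $\sigma$. So the QLLN shows that the left side tends to $\theta_t\Q(\Phi)$.

On the right side, the exponential factor amounts to replacing $g_M$ by $\tilde g\df g_M+te_N/\mu$. On $\{Z_N'>0\}$, which has probability tending to $1$, we apply Lemma \ref{Le_expand} with
\[
G=\cG_N',\qquad w(\sigma)=u(\tilde g\cdot\sigma),\qquad\Psi=\Phi\,\chi_t(\tilde g\cdot\sigma^1-t).
\]
The pattern $g_M$ is independent of $(\cG_N',e_N)$, and $e_N\cdot\sigma\to\mu$ under $\cG_N'$. Hence the overlaps and the variables $\tilde g\cdot\sigma^l$ converge jointly in law to $R$ and $z_l+t$, where $R$ has law $\Q'$. Since $u$ has only countably many discontinuities, we obtain
\begin{equation}\label{key}
\big|\theta_t\Q(\Phi)-A_t(\Q',\Phi)\big|\le C_n\|\Phi\|_\infty B_t(\Q').
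\end{equation}

Now let $t\to\infty$ and use Lemma \ref{Le_tail}. The choice $\Phi=1$ gives $\theta_t\to1$. A general $\Phi$ then gives $\Q=\Q'$. By the assumption of the theorem, $B_t(\Q')=o(\bar u(t))$, so we may compare the terms of order $\bar u(t)$ in (\ref{key}). For $\Phi=1$ this yields
\begin{equation}\label{Laplace}
\Q\big(\e^{-\lambda R_{12}}\big)=\e^{-\lambda}+\lim_{t\to\infty}\frac{\nu(\psi_t)-1}{\bar u(t)}.
\end{equation}
For general $\Phi$ it yields
\[
\Q\Big(\Phi\Big[n\e^{-\lambda R_{1,n+1}}-\sum_{l=1}^n\e^{-\lambda R_{1l}}\Big]\Big)=\Q(\Phi)\Big[\Q\big(\e^{-\lambda R_{12}}\big)-\e^{-\lambda}\Big].
\]
As $R_{11}=1$, this is (\ref{GG}) for $F(r)=\e^{-\lambda r}$. These functions span a dense subspace of $C[-1,1]$, so $\Q=\RPC(q^\star)$ for some $q^\star$. By (\ref{Laplace}), $q^\star$ does not depend on the subsequence.
\end{proof}

\subsection{An upper bound for patterns with labels}

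To prove the QLLN we let the activation depend on the label $g_i\cdot e_N$ as well. We first extend the functional $V$ accordingly.

Let $\Q$ be the law of an array with unit diagonal such that $(R_{kl}-\mu^2)$ is nonnegative definite. To the $z_l$ we adjoin a standard Gaussian $y$ such that, given $R$, the family is jointly Gaussian and $\E yz_l=\mu$. The sequence $(z_l,y)_{l\ge1}$ is exchangeable. We write $[\,\cdot\,]$ for the average under its limiting empirical measure. For bounded $f$ on $\R^2$ and bounded $\phi$, put
\[
V_f^\mu(\Q)\df\E\log[\e^f],\qquad\nu^\mu_{\phi,\Q}(\psi)\df\E\frac{[\psi U]}{[U]}.
\]
If $\Q=\RPC(q)$ with $q\ge\mu^2$, we write $q$ in place of $\Q$. We omit $\mu$ when only functions of the first coordinate are involved. This agrees with (\ref{recursion}) by \cite[Theorem 2.9]{PanBook}. In general $V_f^\mu(q)$ is given by (\ref{recursion}) with $y$ as a parameter, which is integrated in the last step, with $\E y\xi_0=\mu$.

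We only need functions $f$ which are sums of a bounded monotone function of $x$ and a function in $C_b^2(\R^2)$. We call these \emph{regular}. Let $G_N$ be random probability measures on the spheres whose overlap arrays converge in law to $\Q$. Let $e_N$ be unit vectors with $e_N\cdot\sigma\to\mu$ in probability under $G_N$. If $g$ is a pattern independent of $(G_N,e_N)$, and all functions are evaluated at $(g\cdot\sigma,g\cdot e_N)$, then for regular $f$ and bounded continuous $\psi$,
\begin{equation}\label{cont}
\E\log G_N(\e^f)\to V_f^\mu(\Q),\qquad\E\frac{G_N(\psi U)}{G_N(U)}\to\nu^\mu_{\phi,\Q}(\psi).
\end{equation}
To see this, approximate $\log x$ and $1/x$ by polynomials on a compact interval. Each resulting moment is the expectation of a continuous function of finitely many of the $R_{kl}$ and $e_N\cdot\sigma^l$. For the same reason, the right sides are continuous in $\Q$.

If $|f|,|f'|\le B$, then for any probability measure $G$,
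\begin{equation}\label{L1}
|\log G(\e^f)-\log G(\e^{f'})|\le\e^{2B}G(|f-f'|).
\end{equation}
Thus $V_f^\mu$ is Lipschitz in $f$ for the Gaussian $L^1$-norm, uniformly in $\Q$. So is the expected free energy, for any reference measure, as one sees by changing one pattern at a time. This allows us to smooth the monotone part of $f$. In particular, Theorem \ref{Th_known} holds for all our bounded $\phi$. By the bounded differences inequality, it also holds almost surely.

\begin{lemma}\label{Le_V}
Let $\phi$ be bounded, and put $c_U\df\E zU(z)>0$. Let $q,\tilde q\ge\mu^2$.
\begin{itemize}
\item[(i)] If $f\in C_b^2$, then $V^\mu_f(\tilde q)-V^\mu_f(q)\le\frac12\|\partial_xf\|_\infty^2\sup_{0\le m\le1}\int_m^1(q-\tilde q)$.
\item[(ii)] If $\tilde q\ge q$, then $V_\phi(q)-V_\phi(\tilde q)\ge\frac12c_U^2\int_0^1(\tilde q-q)$.
\item[(iii)] If $|\psi|\le1$, then $V^\mu_{\phi+\delta\psi}(q)\le V_\phi(q)+\delta\nu^\mu_{\phi,q}(\psi)+\delta^2/2$ for $\delta\in\R$.
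\item[(iv)] $\int x\,d\nu_{\phi,q}\ge c_U\big(1-\int_0^1q\big)$.
\item[(v)] For given $\phi$ and $\mu\ne0$, the measure $\nu^\mu_{\phi,\Q}$ determines the essential supremum of $R_{12}$ under $\Q$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) and (ii) we may take step paths on a common partition, and a smooth $\phi$. Put $x_l=\xi_0+\dots+\xi_l$. For $l\ge1$, tilt the conditional law of $\xi_l$ by the density $\exp m_l(f_l(x_l)-f_{l-1}(x_{l-1}))$, and denote the resulting expectation by $\tilde\E$. Differentiating (\ref{recursion}) in $x$ shows that $f_l'(x_l)$ is a martingale under $\tilde\E$. It also shows that, with $p_l\df\tilde\E f_l'(x_l)^2$,
\[
\tilde\E f_l''(x_l)=\tilde\E f_{l+1}''(x_{l+1})+m_{l+1}(p_{l+1}-p_l).
\]
The derivative of $V^\mu_f$ in the variance of $\xi_l$ is $\frac12(\tilde\E f_l''(x_l)+m_lp_l)$. Hence
\[
\frac{\partial V^\mu_f}{\partial q_l}=-\frac12(m_{l+1}-m_l)p_l,\qquad0\le p_0\le\dots\le p_k\le\|\partial_xf\|^2_\infty.
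\]
Integrating along the segment from $q$ to $\tilde q$ gives $V_f^\mu(\tilde q)-V_f^\mu(q)=\frac12\int p\,(q-\tilde q)$, where $p$ is nondecreasing with values in $[0,\|\partial_xf\|_\infty^2]$. This proves (i). For $f=\phi$ we have
\[
\sqrt{p_0}\ge\tilde\E\phi'(x_{k+1})=\partial_\delta V_{\phi+\delta\phi'}\big|_{\delta=0}=\E\frac{[U']}{[U]}\ge\E U'(z)=c_U,
\]
which proves (ii).

In (iii), the second derivative in $\delta$ is an expected variance of $\psi$, so it is at most $1$.

For (iv), note that $\E[x]=0$, that $[U]\le1$, and that $[xU]\ge[x][U]$ by monotonicity. Therefore
\[
\E\frac{[xU]}{[U]}=\E\frac{[xU]-[x][U]}{[U]}\ge\E z_1U(z_1)-\E z_1U(z_2)=c_U(1-\E R_{12}).
\]

For (v), fix $r<1$. Given $R$, the variable $z_1-ry/\mu$ has covariance $R_{1l}-r$ with $z_l$, and its variance $\varsigma$ depends only on $r$ and $\mu$. By a Gaussian shift,
\[
\int\e^{s(x-ry/\mu)-s^2\varsigma/2}\,d\nu^\mu_{\phi,\Q}=\E\frac{U(z_1+s(1-r))}{\lim_nn^{-1}\sum_{l\le n}U(z_l+s(R_{1l}-r))}.
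\]
As $s\to\infty$ the numerator tends to $1$, and the denominator is at least $U(-\infty)>0$. So the left side tends to $1/U(-\infty)$ if and only if $\E U(z_2+s(R_{12}-r))\to U(-\infty)$. This happens if and only if $R_{12}<r$ almost surely.
\end{proof}

For a field $h$, let $(\mathbf z_\alpha)_{\alpha\in\mathbb N^k}$ be centered Gaussian vectors in $\R^N$ with $\E\mathbf z_\alpha\mathbf z_{\alpha'}^T=h_{\alpha\wedge\alpha'}I$, realized as sums of independent vectors along the tree. For a finite measure $\varrho$ on the unit sphere, put
\[
\ell_N(\varrho,h)\df\frac1N\E\log\sum_\alpha v_\alpha\int\exp\big[\sqrt N\,\mathbf z_\alpha\cdot\sigma\big]\varrho(d\sigma)-\frac{h_k}2,
\]
where the expectation is over $v$ and $\mathbf z$ only. We say that a sequence $(\varrho_N)$ is \emph{dominated by} $(s,q)\in\R\times\cQ$ if
\[
\limsup_{N\to\infty}\ell_N(\varrho_N,h)\le s-\frac12\int_0^1hq\qquad\text{for every field }h.
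\]

\begin{lemma}\label{Le_prior}
On the cube and on the sphere, $(\rho_N)$ is dominated by $(S(q),q)$ whenever $S(q)<\infty$.
\end{lemma}

\begin{proof}
On the cube, $\ell_N(\rho_N,h)=\ell(h)$. On the sphere, $S$ is nondecreasing in $q$. Approximating from below, we may assume that $q$ is a step path with $q_k<1$, on the same partition as $h$. Put
\[
\delta_l=q_l-q_{l-1},\qquad\Delta_l=h_l-h_{l-1},\qquad D_l=\sum\nolimits_{i=l}^{k+1}m_i\delta_i.
\]
Let $b_1=1/D_1$, $b_{l+1}=b_l+m_l\Delta_l$ and $b=b_{k+1}$. Restricting a Gaussian integral over $\R^N$ to the shell $N\le|x|^2\le N+1$ gives, uniformly in $\mathbf z$,
\[
\log\int\e^{\sqrt N\mathbf z\cdot\sigma}\rho_N(d\sigma)\le\frac N2(b-1-\log b)+\frac{|\mathbf z|^2}{2b}+o(N).
\]
The recursion is explicit for quadratic functions, and we get
\begin{align*}
2\limsup_N\ell_N(\rho_N,h)&\le b-1-\log b+\frac{h_0}{b_1}+\sum_{l=1}^k\frac1{m_l}\log\frac{b_{l+1}}{b_l}-h_k,\\
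2S(q)&=\frac{q_0}{D_1}+\sum_{l=1}^k\frac1{m_l}\log\frac{D_l}{D_{l+1}}+\log D_{k+1}.
\end{align*}
Let $\tau_l=b_lD_l$, so that $\tau_1=1$ and $\tau_{l+1}-\tau_l=m_l(\Delta_lD_{l+1}-b_l\delta_l)$. Using also
\[
h_k-\int_0^1hq=\sum_{i=0}^k\sum_{l=0}^{k+1}\max(m_i,m_l)\Delta_i\delta_l,
\]
we find that $2\limsup_N\ell_N(\rho_N,h)+\int hq-2S(q)$ is at most
\[
-\sum_{l=1}^k\Big(\frac1{m_l}-\frac1{m_{l+1}}\Big)\big(\tau_{l+1}-1-\log\tau_{l+1}\big)\le0.\qedhere
\]
\end{proof}

The next proposition extends the upper bound in Theorem \ref{Th_known} to arbitrary reference measures, fields and labels. The method, which enforces (\ref{GG}) at a contact point, is due to Mourrat \cite{Mourrat}.

\begin{proposition}\label{Pr_upper}
Let $(\varrho_N)$ be deterministic and dominated by $(s,q)$. Let $e_N$ be deterministic unit vectors such that $e_N\cdot\sigma\to\mu$ uniformly on the support of $\varrho_N$. If $f$ is regular and $M'/N\to b>0$, then almost surely the measures
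\[
\varrho_N^+(d\sigma)\df\exp\Big[\sum\nolimits_{i=1}^{M'}f(g_i\cdot\sigma,g_i\cdot e_N)\Big]\varrho_N(d\sigma)
\]
are dominated by $(s+bV_f^\mu(q\vee\mu^2),q)$. If $f$ depends on $x$ only, this holds with $\mu=0$ and without any vectors $e_N$.
\end{proposition}

\begin{proof}
Changing one pattern changes $\ell_N(\varrho_N^+,h)$ by at most $2\|f\|_\infty/N$. Also, $\ell_N$ is $\frac12$-Lipschitz in $h\in L^1$, by (\ref{hder}) below. By bounded differences and Borel--Cantelli, it suffices to bound $\limsup_N\E\ell_N(\varrho_N^+,h^0)$ for each fixed field $h^0$. By (\ref{L1}) we may assume $f\in C_b^2$.

\textit{Step 1.} We set up a maximization problem. Fix $\varepsilon>0$ and a partition (\ref{partition}) of mesh at most $\varepsilon$ on which $h^0$ is a step path. Put $\eta\df N^{-1/10}$ and
\[
W\df V_f^\mu(q\vee\mu^2)+\varepsilon\big(1+2\|\partial_xf\|_\infty^2\big).
\]
Let $H_p$ be centered Gaussian processes with covariance $(\sigma\cdot\sigma')^p$, and let $\Pi$ be a Poisson process of rate one, all independent of each other and of the rest. For $t\in[0,b]$, a field $h$ on our partition, and $x\in[0,2]^N$, let
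\begin{align*}
H(\sigma,\alpha)&\df\sum_{i\le\Pi(tN)}f(g_i\cdot\sigma,g_i\cdot e_N)+\sqrt N\,\mathbf z_\alpha\cdot\sigma+\eta\sqrt N\sum_{p=1}^N2^{-p}x_pH_p(\sigma),\\
\hat F_N(t,h,x)&\df\frac1N\log\sum_\alpha v_\alpha\int\e^{H(\sigma,\alpha)}\varrho_N(d\sigma)-\frac{h_k}2,\qquad F_N\df\E\hat F_N.
\end{align*}
In this proof, $\langle\cdot\rangle$ refers to the corresponding Gibbs measure on pairs $(\sigma,\alpha)$. The event $E_l\df\{\alpha^1\wedge\alpha^2\ge l\}$ has probability $1-m_l$ under $\E\langle\cdot\rangle$, by the invariance of the cascade \cite[Theorem 4.4]{PanBook}. If $\partial_l$ is the derivative which raises $h_l,\dots,h_k$ together, Gaussian integration by parts gives
\begin{equation}\label{hder}
\partial_lF_N=-\tfrac12\E\langle R_{12}1_{E_l}\rangle,\qquad|\partial_{x_p}F_N|\le4^{1-p}\eta^2.
\end{equation}
With a fresh pattern $g$, we also have $\partial_tF_N=\E\log\langle\exp f(g\cdot\sigma,g\cdot e_N)\rangle$.

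Choose $K>h_k^0$ with $\varepsilon K>b(\|f\|_\infty+|W|)$, and restrict to $h_k\le K$. Uniformly in the parameters,
\begin{equation}\label{conc}
\E|\hat F_N-F_N|\le CN^{-1/2}.
\end{equation}
To see this, condition on $\Pi$, the patterns, the $H_p$ and the root component of $\mathbf z$. Write $v_\alpha=w_\alpha/\sum w_{\alpha'}$ with the unnormalized cascade weights. The partition function with weights $w_\alpha$ has the conditional law of a constant multiple of $\sum w_\alpha$, see \cite[Section 2.3]{PanBook}. So the conditional variance of $N\hat F_N$ is at most $4\operatorname{var}(\log\sum w_\alpha)<\infty$. The conditional mean is $1$-Lipschitz in $H$ for the supremum norm. Its variance is therefore $O(N)$, by the Gaussian Poincar\'e inequality, the Efron--Stein inequality, and $\operatorname{var}\Pi(tN)\le bN$.

We claim that the maximum of
\[
\Psi_N(t,h,x)\df F_N(t,h,x)+\frac12\int_0^1hq-tW-\varepsilon h_k-\eta\sum_{p=1}^N4^{-p}(x_p-1)^2
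\]
is at most $s+o(1)$. Since $F_N(b,h^0,x)=\E\ell_N(\varrho_N^+,h^0)+o(1)$, the proposition then follows as $\varepsilon\to0$.

Suppose instead that along a subsequence the maximum stays above some $s'>s$. From now on $(t,h,x)$ is a maximizer, depending on $N$. By domination and equicontinuity in $h$, we have $\Psi_N(0,\cdot,\cdot)\le s+o(1)$ uniformly. Hence $t>0$ for large $N$, and $h_k<K$ by the choice of $K$. Maximality gives
\begin{equation}\label{first}
\partial_tF_N\ge W,\qquad\E\langle R_{12}1_{E_l}\rangle\ge\int_{m_l}^1q-2\varepsilon,\qquad|x_p-1|\le4\eta.
\end{equation}

\textit{Step 2.} We prove (\ref{GG}) at the maximizer. Fix $p$, and put
\[
\Xi\df\eta2^{-p}H_p(\sigma)/\sqrt N,\qquad\gamma\df2\eta4^{-p}(x_p-1),\qquad\delta\df N^{-1/4}.
\]
Displaying only the variable $x_p$, we have by maximality
\[
F_N(x_p\pm\delta)-F_N(x_p)\mp\gamma\delta\le\eta\delta^2.
\]
By Jensen's inequality,
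\begin{align*}
\delta\langle|\Xi-\gamma|\rangle&\le\frac1N\log\big\langle\e^{N\delta(\Xi-\gamma)}+\e^{-N\delta(\Xi-\gamma)}\big\rangle\\
&\le\frac{\log2}N+\max_\pm\big[\hat F_N(x_p\pm\delta)-\hat F_N(x_p)\mp\gamma\delta\big].
\end{align*}
With (\ref{conc}), this gives $\E\langle|\Xi-\gamma|\rangle\le CN^{-1/4}=o(\eta^2)$. On the other hand, integration by parts gives
\[
\E\langle\Phi\,\Xi(\sigma^1)\rangle=\eta^24^{-p}x_p\,\E\Big\langle\Phi\Big(\sum_{l=1}^nR_{1l}^p-nR_{1,n+1}^p\Big)\Big\rangle.
\]
Comparing with $\Phi=1$, we see that every limit of the overlap array satisfies (\ref{GG}) for $F(r)=r^p$, and hence for all $F$. Along a further subsequence, the limit is therefore $\RPC(\tilde q)$ for some $\tilde q$. The array $(R_{kl}-\mu^2)$ is a limit of Gram matrices and also satisfies (\ref{GG}), so $\tilde q\ge\mu^2$.

\textit{Step 3.} The integral of $R_{12}$ over an event of probability $1-m_l$ is at most the integral of its quantile function over $[m_l,1)$. So (\ref{first}) implies $\int_m^1(q-\tilde q)\le3\varepsilon$ for all $m\in[0,1]$. The set $\{q<\mu^2\}$ is an initial interval, and $q\vee\mu^2\le\tilde q$ on it. Hence the same bound holds with $q\vee\mu^2$ in place of $q$. Lemma \ref{Le_V}(i) now gives $V_f^\mu(\tilde q)<W$. But $\partial_tF_N\to V_f^\mu(\tilde q)$ by (\ref{cont}), which contradicts (\ref{first}).
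\end{proof}

\subsection{The law of large numbers: Proof of Theorem \ref{Th_LLN}}

For the rest of the paper we assume the hypotheses of Theorem \ref{Th_main}. Under (b), the usual estimates for spherical caps and Hamming balls provide $r_0\in(0,1)$ and $K,c_0>0$ such that, for large $N$,
\begin{equation}\label{caps}
\cP>-K,\qquad\sup_{\sigma\in\operatorname{supp}\rho_N}\rho_N(\sigma':\sigma\cdot\sigma'>r_0)\le\e^{-(K+c_0)N}.
\end{equation}
We first extend Theorem \ref{Th_known} to unbounded $\phi$. The estimate for adding one constraint which is used in case (b) follows an idea of Talagrand \cite{TalBook}, see also \cite{NS}.

\begin{lemma}\label{Le_free}
$\cP$ is finite, and $N^{-1}\log Z_N\to\cP$ in probability. Under (b), $\E\cG_N^{\otimes2}(R_{12}>r_0)\to0$, and this also holds for every $\phi_j$ in place of $\phi$.
\end{lemma}

\begin{proof}
Let $Z_{N,j}\ge Z_N$ be the partition function for $\phi_j$. We know that $N^{-1}\log Z_{N,j}\to\cP_j$, which settles case (c). In the other cases we replace $\phi$ by $\phi_j$ for one pattern $g$ at a time. Let $G$ and $Z'$ be the Gibbs measure and partition function of the other patterns.

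Under (a), Jensen's inequality gives $V_{\phi_j}\ge\E\phi(z)$, so $\cP$ is finite. It also shows that one replacement raises the expected logarithm of the partition function by at most
\[
\E\log\big(1+\e^{-j}/G(U)\big)\le\E\log\big(1+\e^{-j}/U(z)\big).
\]
This tends to $0$ as $j\to\infty$. The claim follows from Markov's inequality, applied to $\log Z_{N,j}-\log Z_N\ge0$.

Under (b), we argue in the same way with $\log\max(Z,\e^{-KN})$ in place of $\log Z$. This suffices because $\cP>-K$. If $Z'\le\e^{-KN}$, the replacement changes nothing. Otherwise $G^{\otimes2}(R_{12}>r_0)\le\e^{-c_0N}$ by (\ref{caps}), and we condition on $G$. Choose $\kappa_0$ with $U(\kappa_0)\ge1/2$, and put $Y\df G(g\cdot\sigma\ge\kappa_0)$. The change is at most $\min\{KN,\log(1+2\e^{-j}/Y)\}$.

Sample $n$ points from $G$, where $2\le n\le\e^{c_0N/3}$. With probability at least $1-n^2\e^{-c_0N}$, their mutual overlaps are at most $r_0$. By Slepian's inequality, with independent standard Gaussians $z,z_1',\dots,z_n'$,
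\begin{align*}
\tfrac14\PP(Y\le1/n)&\le\E(1-Y)^n\\
&\le n^2\e^{-c_0N}+\PP\Big(\sqrt{r_0}\,z+\sqrt{1-r_0}\,\max_{l\le n}z_l'<\kappa_0\Big)\le Cn^{-c_1}
\end{align*}
for some $c_1\in(0,1)$. For the last bound, distinguish whether $\max z_l'\ge\sqrt{\log n}$ or not. Thus the event $\{Y<\e^{-c_0N/3}\}$ contributes $o(1)$ to the expected change. On its complement, $Y^{-c_1/2}$ has bounded mean. As $\log(1+x)\le Cx^{c_1/2}$, the expected change is at most $C\e^{-c_1j/2}+o(1)$, with $C$ independent of $j$. This proves the convergence.

The last assertion follows from (\ref{caps}), since with high probability the Gibbs measures have density at most $\e^{KN}$ with respect to $\rho_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_LLN}]
Let $q^j$ be any minimizer of $\Parisi(\cdot,\phi_j)$. If $\phi$ is bounded, then $\phi_j=\phi$ for large $j$, and for those $j$ we take $q^j$ to be one fixed but arbitrary minimizer. The test functions $\psi$ below are smooth and compactly supported, with $|\psi|\le1$.

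\textit{Step 1.} We prove that $e_N\cdot\sigma$ converges. Put $\bar\nu_j\df\nu_{\phi_j,q^j}$ and
\[
\bar L_{N,\sigma}\df\frac1{M_0}\sum_{i\le M_0}\delta_{X_{\sigma,i}}.
\]
Fix $\delta>0$. Starting from Lemma \ref{Le_prior} with $q=q^j$, apply Proposition \ref{Pr_upper} to the first $M_0$ patterns with $f=\phi_j\pm\delta\psi$. Conditionally on these, apply it to the remaining patterns with $f=\phi_j$. Take $h=0$, and use $\phi\le\phi_j$ and Lemma \ref{Le_V}(iii). We get, almost surely,
\[
\limsup_N\frac1N\log\Big(Z_N\big\langle\e^{\pm\delta M_0(\bar L_{N,\sigma}(\psi)-\bar\nu_j(\psi))}\big\rangle\Big)\le\cP_j+\frac{a\delta^2}4.
\]
By Lemma \ref{Le_free} and Markov's inequality, with high probability,
\begin{equation}\label{Chernoff}
\cG_N\big(|\bar L_{N,\sigma}(\psi)-\bar\nu_j(\psi)|>\delta\big)\le\exp N\big[\cP_j-\cP-a\delta^2/4+o(1)\big].
\end{equation}
The exponent is negative for all large $j$. Hence $\bar\nu_j(\psi)$ is a Cauchy sequence, and $\bar L_{N,\sigma}(\psi)$ converges in probability to its limit.

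The bound on the operator norm of a Gaussian matrix gives $\sup_\sigma\int x^2d\bar L_{N,\sigma}\le C$ with high probability. Applying the above to $\phi_j$ in place of $\phi$ shows that also $\int x^2d\bar\nu_j\le C$, uniformly in $j$. So the first moments converge as well. Since $|g_1+\dots+g_{M_0}|^2/(M_0N)\to1$, we obtain
\begin{equation}\label{mu}
e_N\cdot\sigma\to\mu\df\sqrt{a/2}\,\lim_j\int x\,d\bar\nu_j
\end{equation}
in probability. The argument applies equally with $M-1$ patterns.

\textit{Step 2.} We prove that $L_{N,\sigma}$ converges. Choose $\delta_N\to0$ so slowly that the set $\Sigma_N\df\{\sigma:|e_N\cdot\sigma-\mu|\le\delta_N\}$ satisfies $\E\cG_N(\Sigma_N)\to1$. The measures
\[
\varrho_N(d\sigma)\df1_{\Sigma_N}(\sigma)\exp\Big[\sum\nolimits_{i\le M_0}\phi_j(X_{\sigma,i})\Big]\rho_N(d\sigma)
\]
depend only on the first $M_0$ patterns. They are almost surely dominated by $(S(q^j)+\frac a2V_{\phi_j}(q^j),q^j)$, because this is true even without the indicator. Sizes $N$ with $\varrho_N=0$ can be ignored in what follows. Condition on these patterns, and apply Proposition \ref{Pr_upper} to the others with $f(x,y)=\phi_j(x)\pm\delta\psi(x,y)$. Put
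\[
\hat q^j\df q^j\vee\mu^2,\qquad\nu_j\df\nu^\mu_{\phi_j,\hat q^j},\qquad U_j\df\e^{\phi_j}.
\]
By Lemma \ref{Le_V}(ii) and (iii), almost surely,
\begin{align*}
\limsup_N\frac1N\log\Big(Z_N\big\langle1_{\Sigma_N}&\e^{\pm\delta(M-M_0)(L_{N,\sigma}(\psi)-\nu_j(\psi))}\big\rangle\Big)\\
&\le\cP_j+\frac{a\delta^2}4-\frac a4c_{U_j}^2\int_0^1(\hat q^j-q^j).
\end{align*}
As $c_{U_j}\to c_U>0$, the case $\delta=0$ shows that
\begin{equation}\label{qhat}
\lim_{j\to\infty}\int_0^1(\hat q^j-q^j)=0.
\end{equation}
For $\delta>0$ we argue as in (\ref{Chernoff}), and tightness again follows from the operator norm bound. We conclude that the $\nu_j$ converge weakly to a probability measure $\nu$, and that $L_{N,\sigma}\to\nu$ in probability.

\textit{Step 3.} We prove that $\mu>0$. By (\ref{mu}) and Lemma \ref{Le_V}(iv), it suffices to show that $\limsup_j\int q^j<1$. If $\phi$ is bounded, or under (a), we have
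\[
S(q^j)=\cP_j-aV_{\phi_j}(q^j)\le a\E|\phi(z)|.
\]
The claim follows, since $S$ is lower semicontinuous and $S(1)=\infty$.

Before treating (b), we note a consequence for bounded $\phi$. By Step 2, every minimizer $q$ satisfies $q\ge\mu^2$ and $\nu=\nu^\mu_{\phi,q}$. By symmetry between patterns and (\ref{cont}), also $\nu=\nu^\mu_{\phi,\Q'}$ for every limit point $\Q'$ of the law of the overlap array of $\cG_N'$. The density of $\cG_N$ with respect to $\cG_N'$ is bounded above and below. So Lemma \ref{Le_V}(v) shows that
\begin{equation}\label{top}
\sup q=\max\operatorname{supp}\zeta\quad\text{for every limit point $\zeta$ of the law of $R_{12}$.}
\end{equation}
Under (b), we apply (\ref{top}) to each $\phi_j$. By Lemma \ref{Le_free}, $q^j\le r_0$ for all $j$. This finishes the proof.
\end{proof}

\subsection{The order parameter: Proof of Theorem \ref{Th_main}}

By Theorem \ref{Th_LLN}, a QLLN holds with $\mu>0$. Under (a), $U$ is continuous. Under (b) or (c), no limit point of the law of $R_{12}$ charges $1$, by Lemma \ref{Le_free} or (\ref{top}) respectively. So Theorem \ref{Th_universal} gives the convergence to $\RPC(q^\star)$.

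It remains to identify $q^\star$. Let $\bar q$ be a limit point of $(q^j)$. By (\ref{qhat}), the paths $\hat q^j$ tend to $\bar q$ along the same subsequence. Under (b), $\bar q\le r_0$. Under (c), $\sup\bar q<1$, because all minimizers have the same supremum by (\ref{top}). In all three cases, Lemma \ref{Le_tail} gives $B_t(\RPC(\bar q))=o(\bar u(t))$.

The exponential factor in $\psi_t$ shifts every $z_l$ by $t$. Hence, under $\RPC(\hat q^j)$,
\[
\nu_j(\psi_t)=\E\frac{[\chi_t(x)U_j(x+t)]}{[U_j(x+t)]}.
\]
Apply Lemma \ref{Le_expand} with $n=1$ to the random measure $[\,\cdot\,]$, and let $j\to\infty$ along the subsequence. The second marginal of every $\nu_j$ is standard Gaussian, so $\nu_j(\psi_t)\to\nu(\psi_t)$. Moreover, $U_j\to U$ uniformly and $\RPC(\hat q^j)\to\RPC(\bar q)$. We obtain
\[
\big|\nu(\psi_t)-A_t(\RPC(\bar q),1)\big|\le CB_t(\RPC(\bar q))=o(\bar u(t)).
\]
By Lemma \ref{Le_tail} and (\ref{Laplace}), for every $\lambda\in\R$,
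\[
\int_0^1\e^{-\lambda\bar q(m)}dm=\e^{-\lambda}+\lim_{t\to\infty}\frac{\nu(\psi_t)-1}{\bar u(t)}=\int_0^1\e^{-\lambda q^\star(m)}dm.
\]
Therefore $\bar q=q^\star$, and $q^j\to q^\star$. For bounded $\phi$, the path $\bar q$ was an arbitrary minimizer, so the minimizer is unique. For unbounded $\phi$, each $\phi_j$ inherits (a) or (b), so each $q^j$ is unique. \qed

\end{document}
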